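# Ergodicity of Two Soft Spheres in Any Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a particle moving on a flat torus $\mathbb T^d$, $d\ge2$, among finitely many spherically symmetric repelling potentials with disjoint supports. The potentials are of Kubo's type, which includes the truncated Coulomb, Yukawa and inverse power potentials. We show that below an explicit energy the flow is ergodic and its collision map is mixing. Consequently, two particles interacting through such a potential form an ergodic system. For $d\ge3$ the earlier theory of soft billiards gave only hyperbolicity. We assume neither algebraicity, nor a finite horizon, nor a complexity bound. The usual regularity assumption on iterated singularities is replaced by a proof that invariant functions have bounded variation.

Primary subject classification: 37C83

Secondary subject classification: 37A25, 37D25

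## §1. Introduction

This paper establishes the ergodicity of a particle moving among repelling potentials of finite range on a torus of any dimension. Such systems are called *soft billiards*. They arise from the periodic Lorentz gas when the hard scatterers are replaced by central force fields. With one scatterer they describe the relative motion of two interacting particles in a periodic box.

For hard balls, dimension is no longer an obstacle. Sinai proved the ergodicity of two discs [Sin(1970)], Sinai and Chernov treated two balls in all dimensions [S-Ch(1987)], and Simányi completed the case of any number of balls [Sim(2009)], [Sim(2013)].

For soft interactions, the ergodic theory has been planar. Kubo [Ku(1976)] proved ergodicity at low energies for a natural class of repelling potentials. Knauf [Kn(1987)] treated attracting Coulombic potentials, and Donnay and Liverani [D-L(1991)] gave general criteria in terms of the scattering angle. Bálint and Tóth obtained exponential decay of correlations for a class of planar soft billiards [B-T(2003)]. They then proved hyperbolicity for many potentials in higher dimensions [B-T(2006)], but did not prove ergodicity there.

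Two difficulties appear when $d\ge3$. First, the local ergodic theorems of [S-Ch(1987)] and [L-W(1995)] need some regularity of the iterated singularity sets. Bálint, Chernov, Szász and Tóth found that these sets can be very irregular, and they recovered the theorem for algebraic scatterers [B-Ch-Sz-T(2002)]. The alternative approach of [B-B-T(2008)] relies on a growth property obtained under a complexity hypothesis. The scattering angle of a potential is in general transcendental, and the two-particle system has infinite horizon.

Second, a repelling potential focuses in the plane of the orbit and disperses across that plane. The usual argument that a convex wave front never contracts is therefore unavailable.

We call $V:(0,\infty)\to\mathbb R$ a *Kubo potential of range $R$* if it vanishes for $r\ge R$, is $C^\infty$ on $(0,R]$, and satisfies

$$
F:=-V'(R-0)>0,\qquad rV'(r)\ \text{is nondecreasing on }(0,R].
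$$

Examples are $A(r^{-p}-R^{-p})$, $A(e^{-ar}/r-e^{-aR}/R)$ and $A\log(R/r)$, with arbitrary $A,p,a>0$. Our result is the following.

**Theorem.** *Let $d\ge2$. Place finitely many Kubo potentials on a flat torus $\mathbb T^d$, so that their supports lift to pairwise disjoint closed balls in $\mathbb R^d$. Let $E>0$. Assume that any two distinct lifted balls $B,B'$, with boundary forces $F,F'$, satisfy*

$$
\operatorname{dist}(B,B')>2E\Big(\frac1F+\frac1{F'}\Big).
$$

*Then the Hamiltonian flow of a particle in this field is ergodic on the surface of energy $E$. Its collision map is mixing and has no zero Lyapunov exponents.*

**Corollary.** *Let two particles of arbitrary masses on $\mathbb T^d$, $d\ge2$, interact through a Kubo potential of range $R$. Suppose that the shortest period of the torus has length $L_0>2R$. Set the total momentum to zero and factor out the common translations. Then the system is ergodic at every energy $0<E<(L_0-2R)F/4$.*

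**Remark 1.1.** The new assertions are ergodicity and mixing for $d\ge3$. Hyperbolicity comes from the mechanism studied in [B-T(2006)]. We derive it again because we need quantitative estimates.

**Remark 1.2.** Theorem 2.4 below is more general. It also covers dilute arrays of refracting balls, which focus in every direction, and mixtures of these with hard and soft spheres.

**Remark 1.3.** By the theory of [K-S(1986)], [Ch-H(1996)] and [O-W(1998)], the collision map is then K-mixing and Bernoulli. We make no claim about mixing of the flow, or about three or more particles. Some condition at the edge of the support is needed, since smooth potentials can produce elliptic islands [D(1999)].

**The Organization of the Paper.** In §2 we set up the collision map and state the results taken from the literature. In §3 we prove Main Lemma 3.1: a bounded function $f$ that is constant along stable and unstable manifolds is locally constant. In §4 we deduce the Theorem.

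The Main Lemma is proved in three steps.

(a) Locally, the points whose stable manifold is shorter than $\delta$ have measure $O(\delta)$. The part of this measure caused by late singularities is an arbitrarily small multiple of $\delta$. This is the tail bound of [S-Ch(1987)], adapted to our setting.

(b) By Hopf's argument, translating $f$ by $\delta$ changes it only on a set of measure $O(\delta)$. Hence $Df$ is a measure.

(c) We split $Df$ according to the sign of Wojtkowski's quadratic form [W(1985)], [L-W(1995)]. One part gives no mass to future singularities, and the other gives none to past singularities. The second assertion of (a) then shows that both parts vanish.

For smooth hypersurfaces, the sign criterion in (c) and its use in measure estimates on thin layers are due to Chernov and Simányi [Ch-Sim(2007)] and Simányi [Sim(2009), §3].

Appendix I computes the scattering angle. Appendix II proves the estimates that replace the monotonicity of wave fronts.

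## §2. Prerequisites

Fix a flat torus and finitely many closed balls $B_i$ of radii $R_i$ in it, with pairwise disjoint lifts. The *gap* between two lifted balls is their distance. Outside the balls the particle moves with unit speed. Put $m=d-1$. We omit the index $i$ when it is clear.

**The collision map.** The oriented lines through the interior of $B_i$ form the connected $2m$-dimensional manifold

$$
M_i=\{(y,v):\ |v|=1,\ y\perp v,\ |y|<R_i\}.
$$

Here $v$ is the direction, and $y$ joins the center to the nearest point of the line. We write $b=|y|$ for the impact parameter and $h=\sqrt{R^2-b^2}$ for half the chord. Let $M$ be the disjoint union of the $M_i$, with the finite measure $\mu=dy\,dv$ and the metric induced from $\mathbb R^{2d}$. The sets $M^\varepsilon=\{b\le R-\varepsilon\}$ are compact.

A spherically symmetric scatterer rotates an incoming line about its center by a *deflection angle* $\vartheta(b)$. The outgoing line is $\Sigma(y,v)=(y',v')$, where

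$$
v'=\cos\vartheta\,v+\frac{\sin\vartheta}{b}\,y,\qquad
y'=\cos\vartheta\,y-b\sin\vartheta\,v. \tag{2.1}
$$

With $\vartheta$ we associate the nonnegative functions

$$
\kappa_1=|\vartheta'|,\quad \ell_1=\frac{\operatorname{sgn}\vartheta'-1}{\vartheta'},\qquad
\kappa_2=\frac{|\sin\vartheta|}{b},\quad \ell_2=b\,\frac{\operatorname{sgn}(\sin\vartheta)-\cos\vartheta}{\sin\vartheta},
$$

and $\ell=\max(\ell_1,\ell_2)$.

**Definition 2.2.** A scatterer is *admissible* if the following conditions hold.

1. $\vartheta(0)\in\{0,\pi\}$, and $\vartheta-\vartheta(0)$ extends to a smooth odd function on $(-R,R)$. Moreover, $\vartheta'\ne0$ on $[0,R)$ and $\sin\vartheta\neq0$ on $(0,R)$.
2. $|\vartheta'|+|\vartheta''|\le C(R-b)^{-C}$.
3. $\ell$ is bounded, and $|\ell_1-\ell_2|\le C\min(\kappa_1,\kappa_2)$.

Its *overhang* is $\lambda=\sup_b\max(\ell-h,0)$.

We assume that all scatterers are admissible and that, for some $\tau_0>0$, distinct lifted balls satisfy

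$$
\operatorname{dist}(B,B')\ge\lambda(B)+\lambda(B')+\tau_0. \tag{2.3}
$$

By condition 1, $\Sigma$ is a diffeomorphism of each $M_i$. Linear flows on a torus are recurrent, so the line $\Sigma x$ eventually enters another lifted ball. Let $\mathcal S$ be the set of $x$ for which its first contact with another ball is tangential. For $x\notin\mathcal S$, let $Tx$ be the line $\Sigma x$, regarded as an incoming line of the next ball. The *collision map* $T$ is smooth and injective on the open set $M\setminus\mathcal S$.

Let $M^+$ be the set of points whose forward orbit avoids $\mathcal S$. We write $x_j=T^jx$, and $w_j=DT^jw$ for tangent vectors.

**Theorem 2.4.** *For admissible scatterers satisfying (2.3), the map $T$ is mixing with respect to normalized $\mu$, and its Lyapunov exponents are nonzero.*

**Tangent vectors.** Given a base point on a line, a variation of that line is a pair $(\delta q,\delta v)\in v^\perp\times v^\perp$. Advancing the base point by $t$ acts by $P(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}$. The symplectic form is

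$$
\omega(w,\tilde w)=\langle\delta v,\delta\tilde q\rangle-\langle\delta q,\delta\tilde v\rangle ,
$$

and its volume is a multiple of $\mu$.

Take the points nearest to the center as base points, so that $\delta y=\delta q-\langle y,\delta v\rangle v$. Differentiating (2.1) shows that $D\Sigma$ acts by

$$
\begin{pmatrix}1&0\\ \vartheta'&1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}\cos\vartheta&-b\sin\vartheta\\ b^{-1}\sin\vartheta&\cos\vartheta\end{pmatrix}. \tag{2.5}
$$

The first matrix takes components along $y$ to components along $y'$. The second acts on components orthogonal to $y$ and $v$.

A matrix of determinant one with both diagonal entries $a$ and lower left entry $c\neq0$ equals

$$
(\operatorname{sgn}c)\,P(-l)\begin{pmatrix}1&0\\|c|&1\end{pmatrix}P(-l),
\qquad l=\frac{\operatorname{sgn}c-a}{c}.
$$

For the matrices (2.5), the pairs $(|c|,l)$ are $(\kappa_1,\ell_1)$ and $(\kappa_2,\ell_2)$. This is the defocusing mechanism of [D-L(1991)] and [B-T(2006)] in matrix form.

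Let $K$ and $L$ be the symmetric operators on $v^\perp$ with eigenvalues $\kappa_1,\ell_1$ along $y$ and $\kappa_2,\ell_2$ on its orthogonal complement. Define $L^+$ on $(v')^\perp$ in the same way, using $y'$. By condition 1, the two pairs of eigenvalues have equal limits at $b=0$. Thus these operators are continuous on $M$, and $K>0$.

We use the incoming and outgoing coordinates

$$
(\xi,\eta)=(\delta q-L\delta v,\ \delta v),\qquad
(\xi^+,\eta^+)=(\delta q'+L^+\delta v',\ \delta v').
$$

The norm $\|w\|^2=|\xi|^2+|\eta|^2$ is uniformly equivalent to the Riemannian norm.

Let $\Gamma(x)$ be the segment of $\Sigma x$ between its points nearest to the centers of the departure and arrival balls. Let $t(x)$ be its length. Along an orbit we have

$$
\begin{aligned}
\xi_j^+&=O_j\xi_j, & \eta_j^+&=O_j(\eta_j+K_j\xi_j),\\
\xi_{j+1}&=\xi_j^++D_j\eta_j^+,\qquad & \eta_{j+1}&=\eta_j^+,
\end{aligned}\tag{2.6}
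$$

where $O_j$ is an isometry and $D_j=t(x_j)-L_j^+-L_{j+1}$. The length $t(x_j)$ is at least the gap plus the two half chords. Hence (2.3) gives

$$
D_j\ge\tau_j:=t(x_j)-\ell(x_j)-\ell(x_{j+1})\ge\tau_0 .
$$

By (2.6), $T$ is symplectic and preserves $\mu$.

Define

$$
Q^-=\langle\xi,\eta\rangle,\qquad Q^+=\langle\xi^+,\eta^+\rangle,\qquad Q=\tfrac12(Q^-+Q^+).
$$

These forms are nondecreasing along orbits, because

$$
Q_j^+-Q_j^-=\langle K_j\xi_j,\xi_j\rangle,\qquad
Q_{j+1}^--Q_j^+=\langle D_j\eta_{j+1},\eta_{j+1}\rangle. \tag{2.7}
$$

The time reversal $I(y,v)=(y',-v')$ conjugates $T$ to $T^{-1}$. It preserves $b$ and $\mu$, and changes the signs of $Q$ and $\omega$. Every statement below about stable objects therefore has an unstable counterpart.

**Stable subspaces.** For $x\in M^+$ put $E^s(x)=\{w:\sup_{j\ge0}\|w_j\|<\infty\}$. The next proposition is proved in Appendix II.

**Proposition 2.8.** *The subspace $E^s(x)$ is Lagrangian and depends continuously on $x\in M^+$. For $w\in E^s(x)$ put $a_j^2=|\xi_j|^2+|Q_j^-|$. Then*

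$$
|\xi_j|+\|w_{j+1}\|\le Ca_j .
$$

*For each $\varepsilon>0$ there are $C_\varepsilon$ and $\theta_\varepsilon<1$ such that:*

*(i) if $k$ of the points $x_0,\dots,x_j$ lie in $M^\varepsilon$, then $a_j\le C_\varepsilon\theta_\varepsilon^k\|w\|$;*

*(ii) if $j\ge1$ and $x_j\in M^\varepsilon$, then $a_j\le C_\varepsilon j^{-1/2}\|w\|$;*

*(iii) if $x\in M^\varepsilon$, then $Q(w)\le-\|w\|^2/C_\varepsilon$.*

In particular, a variation $w\in E^s(x)$ moves the endpoints of $\Gamma(x_j)$, and the numbers $b(x_j)$ and $b(x_{j+1})$, with speed at most $Ca_j$.

**Singularities.** A *characteristic vector* of a hypersurface is a nonzero vector that is $\omega$-orthogonal to its tangent space.

**Lemma 2.9.** *The set $M\setminus M^+$ is covered by countably many smooth hypersurfaces whose characteristic vectors satisfy $Q<0$.*

**Proof.** Suppose that $\Sigma x$ first touches a ball at a point with unit normal $e$. With that point as base point, the hypersurface of tangent lines has tangent space $\{\langle\delta q,e\rangle=0\}$ and characteristic vector $(0,e)$.

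Let $u$ be the distance back to the outgoing base point. By (2.3), $u\ge\ell(x)+\tau_0$. The characteristic vector has $\xi^+=-(u-L^+)e$ and $\eta^+=e$, so $Q\le Q^+<0$. Pulling back by a smooth branch of $T^j$ preserves characteristic vectors and does not increase $Q$. ∎

For $x\notin\mathcal S$, let $R'$ be the radius of the arrival ball. Define the *clearance*

$$
z(x)=\min\big\{R'-b(Tx),\ \operatorname{dist}(\Gamma(x),\ \text{all other lifted balls})\big\}>0,
$$

where "other" excludes the departure and arrival balls.

**Lemma 2.10.** *We have $\mu\{z\le r\}\le Cr$, and*

$$
\lim_{\varepsilon\to0}\ \limsup_{r\to0}\ \frac1r\,\mu\{x\notin M^\varepsilon: z(x)\le r\}=0 .
$$

**Proof.** We may take $r$ smaller than all gaps and radii. Let $\mathcal L_r$ be the set of pairs consisting of a ball $B_i$ and a line with impact parameter in $[R_i-r,R_i+r]$. Then $\mathcal L_r\cong\mathcal L_0\times[-r,r]$, and its measure is at most $Cr$.

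If $z(x)\le r$, then $\Sigma x$ and the ball responsible for the small clearance form an element of $\mathcal L_r$. We recover $x$ by following this line backward to the preceding ball and applying $\Sigma^{-1}$. This operation preserves measure on each of its countably many branches. The first assertion follows.

Almost every line in $\mathcal L_0$ has both half-lines dense in the torus, and is tangent to only one lifted ball. For $d=2$, the latter holds because two circles have finitely many common tangents. For $d\ge3$, fix a direction not parallel to any line of centers. The tangent lines of two different balls then form distinct spheres in $v^\perp$, whose intersection is null in each.

Thus almost every tangent line meets its preceding ball transversally. The open sets $\mathcal O_\varepsilon\subset\mathcal L_0$ on which it does so with $b<R-\varepsilon$ increase to a set of full measure. For compact $Z\subset\mathcal O_\varepsilon$, the same property holds on $Z\times[-r,r]$ when $r$ is small. The upper limit in the lemma is therefore at most $C\operatorname{vol}(\mathcal L_0\setminus\mathcal O_\varepsilon)$. ∎

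**Invariant manifolds.** We use the theory of Katok and Strelcyn [K-S(1986), Parts I and II]; see also [L-W(1995), §8]. Put $\varrho(x)=\operatorname{dist}(x,\mathcal S\cup\partial M)$. The hypotheses are that $DT$, $(DT)^{-1}$ and $D^2T$ are bounded by a power of $1/\varrho$, and that $\mu\{\varrho<r\}$ is bounded by a positive power of $r$.

To check them, put $\Delta=\min(R-b,1/t)$. A flight has the form $(y,v)\mapsto(y-c+\langle c,v\rangle v,\,v)$, where $c$ joins the two centers. By condition 2, the derivatives in question are bounded by a power of $1/\Delta$. A rotation about the departure center through an angle $O(1/t)$ makes a long flight miss its arrival ball. Hence $\varrho\le C\Delta$, which gives the derivative bounds.

Conversely, $\varrho$ is bounded below by a constant times a power of $\min(\Delta,z)$. The function $t$ is integrable, since the free flights are disjoint in $\mathbb T^d\times\mathbb S^{d-1}$. Together with Lemma 2.10, this gives the measure bound.

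Almost every orbit visits some $M^\varepsilon$ with positive frequency. Proposition 2.8(i) then gives $m$ negative Lyapunov exponents, and time reversal gives $m$ positive ones.

The Katok–Strelcyn theorems now say that almost every $x$ lies in the interior of an $m$-dimensional $C^1$ disc $W^s_{\rm loc}(x)\subset M^+$. Its tangent vectors contract exponentially, uniformly over the disc. These discs are absolutely continuous, in the following two senses.

(AC1) A $\mu$-null set meets $W^s_{\rm loc}(x)$ in a null subset of that disc, for almost every $x$.

(AC2) Let $Z$ be a null subset of an $m$-dimensional $C^1$ submanifold $W$. Then the set of $x$ for which $W^s_{\rm loc}(x)$ meets $W$ transversally at a point of $Z$ is $\mu$-null.

A *stable disc through $x$* is an $m$-dimensional disc containing $x$ that some $T^n$, $n\ge0$, maps smoothly into $W^s_{\rm loc}(x_n)$. Its tangent space at each point $y$ is $E^s(y)$. Unstable discs are defined by time reversal.

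**Hopf's argument.** Let $\mathcal H$ consist of the bounded measurable real functions $f$ with the following property. There is a set $G$ of full measure such that $f(x)=f(y)$ whenever $x,y\in G$ and $\operatorname{dist}(T^nx,T^ny)\to0$, either as $n\to+\infty$ or as $n\to-\infty$. If $f\in\mathcal H$, then $f\circ T\in\mathcal H$.

A theorem of Coudène [Cou(2007)] applies to any invertible measure-preserving map of a metric space with a finite Borel measure. It says that, for bounded $g$, every weak $L^2$ accumulation point of $g\circ T^n$ belongs to $\mathcal H$.

**Lemma 2.11.** *Let $f\in\mathcal H$. For almost every pair $(x,x')$, if a stable disc through $x$ meets an unstable disc through $x'$, then $f(x)=f(x')$.*

**Proof.** By the unstable version of (AC1), almost every $x'\in G$ has the property that $G$ is of full measure in all unstable discs through $x'$. These discs are covered by countably many $C^1$ manifolds. They are transversal to stable discs, since $Q$ has opposite signs on the two tangent spaces.

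Apply (AC2) to their smooth images under all $T^n$. For almost every $x\in G$, every intersection point in question then belongs to $G$. The value of $f$ at that point equals both $f(x)$ and $f(x')$. ∎

## §3. Local Constancy (Measure Estimates and Bounded Variation)

**Main Lemma 3.1.** *Every $f\in\mathcal H$ is almost everywhere constant on each $M_i$.*

The proof occupies this section. Assume $|f|\le1$ and fix $x_*\in M$. Since $M_i$ is connected, it suffices to prove that $f$ is constant near $x_*$.

Choose $\varepsilon_0>0$ with $x_*\in\operatorname{int}M^{2\varepsilon_0}$. Take smooth coordinates $(X^u,X^s)\in\mathbb R^m\times\mathbb R^m$ whose differential at $x_*$ is $(\xi+p,\xi-p)$, where $p=\eta+K\xi/2$. At $x_*$ we then have $4Q=|dX^u|^2-|dX^s|^2$.

By Proposition 2.8(iii) and the continuity of $Q$, there are a coordinate ball $U'\subset M^{2\varepsilon_0}$ about $x_*$ and a number $\gamma<1$ such that, throughout $U'$,

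$$
|dX^u|\le\gamma|dX^s|\ \text{ on }E^s,\qquad |dX^s|\le\gamma|dX^u|\ \text{ on }E^u.
$$

Let $U$ be a smaller concentric ball. Constants may now depend on this chart. On it, $\mu$ is comparable to Lebesgue measure.

A *stable $\delta$-disc* through $x$ is a stable disc in $U'$ that is a graph over the closed $\delta$-ball centered at $X^s(x)$. Such a graph is $\gamma$-Lipschitz. Let $Y^s(\delta)$ be the set of $x\in U$ with no stable $\delta$-disc, and define $Y^u(\delta)$ similarly. Measures of these sets may be read as outer measures.

**Lemma 3.2.** *(a) For small $\delta$, both $Y^s(\delta)$ and $Y^u(\delta)$ have measure at most $C\delta$.*

*(b) For each $\alpha>0$ there is an integer $N$ with the following property. If $Z\subset U$ is compact and $T^N$ is defined and smooth near $Z$, then $\mu(Y^s(\delta)\cap Z)\le\alpha\delta$ for all small $\delta$.*

**Proof.** Fix $0<\varepsilon\le\varepsilon_0$ and put $\theta=\theta_{\varepsilon_0}$. For $x\in U\cap M^+$, let $k_j(x)$ be the number of indices $0\le i\le j$ with $x_i\in M^{2\varepsilon_0}$. Define

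$$
r_j(x)=\begin{cases}
\min\big(c_1\theta^{k_j(x)},\,c_\varepsilon j^{-1/2}\big),& j\ge1\text{ and }x_j\in M^{2\varepsilon},\\[2pt]
c_1\theta^{k_j(x)},&\text{otherwise.}
\end{cases}
$$

By Proposition 2.8 we can choose the constants, with $c_1$ independent of $\varepsilon$, so that the following holds.

Suppose that $y\in U'\cap M^+$ visits the same balls as $x$ up to time $j$, and that $|b(y_i)-b(x_i)|\le\varepsilon$ for $i\le j$. Then any $w\in E^s(y)$ with $|dX^s(w)|\le1$ moves the endpoints of $\Gamma(y_j)$, the numbers $b(y_j)$ and $b(y_{j+1})$, and the point $y_{j+1}$ with speed at most $r_j(x)/2$.

*Claim.* Let $N\ge0$, and let $\delta$ be small in terms of $\varepsilon$ and the chart. Consider the points $x\in U$ for which $T^N$ is smooth near the closed $2\delta$-ball about $x$, and

$$
z(x_j)>r_j(x)\,\delta\qquad\text{for all }j\ge N. \tag{3.3}
$$

Almost every such point has a stable $\delta$-disc.

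By recurrence, $k_j(x)\to\infty$. Also, there are $\rho>0$ and arbitrarily large $n$ for which $x_n$ has intrinsic distance at least $\rho$ from the boundary of $W^s_{\rm loc}(x_n)$. Choose such an $n>N$ with $r_{n-1}(x)\delta<\rho$.

Let $\mathcal O$ be the open set of points whose first $n$ flights are nonsingular and reach the same lifted balls as those of $x$. The set

$$
W=U'\cap\mathcal O\cap T^{-n}W^s_{\rm loc}(x_n)
$$

is a $C^1$ manifold tangent to $E^s$, and $X^s$ is a local diffeomorphism on it.

Starting at $x$, lift to $W$ a radius of the $\delta$-ball about $X^s(x)$. The lift stays within $2\delta$ of $x$. As long as its impact parameters up to time $n$ stay within $\varepsilon$ of those of $x$, the speed bound shows that they in fact stay within $c_1\delta/2<\varepsilon$. By continuity, the speed bound applies along the whole lift.

By (3.3), the $j$-th clearance stays at least $z(x_j)/2$ for $N\le j<n$. The earlier flights are nonsingular by assumption. So the lift remains in a compact subset of $U'\cap\mathcal O$. Its image under $T^n$ has length less than $\rho$, so it does not reach the boundary of the local manifold either. Each radius therefore lifts completely, and the lifts form the required graph. This proves the Claim.

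We now estimate the measure of the set where (3.3) fails. For fixed $k\ge1$, the sets

$$
T^j\{x\in U\cap M^+:\ k_j(x)=k\},\qquad j\ge0,
$$

are pairwise disjoint. Indeed, $j$ is the time of the $k$-th visit to $M^{2\varepsilon_0}$ on the backward orbit of $T^jx$.

Take first $N=0$ and $\varepsilon=\varepsilon_0$. By invariance of $\mu$ and Lemma 2.10, condition (3.3) fails on a set of measure at most

$$
\sum_{k\ge1}\mu\{z\le c_1\theta^k\delta\}\le C\delta .
$$

This and time reversal prove (a).

For $N\ge1$, the same disjointness gives the bound

$$
\sum_{k\ge1}\mu\{y\notin M^{2\varepsilon}:z(y)\le c_1\theta^k\delta\}
+C\delta\sum_{k\ge1}\min\big(c_1\theta^k,c_\varepsilon N^{-1/2}\big).
$$

By Lemma 2.10, we can choose $\varepsilon$ so that the first term is at most $\alpha\delta/2$ for small $\delta$. We then choose $N$ so that the second term is at most $\alpha\delta/2$. For small $\delta$, the smoothness assumption of the Claim holds at every point of $Z$. This proves (b). ∎

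For a constant vector $e$ in the chart, let $|\partial_ef|(U_1)$ denote the total variation on an open set $U_1$ of the distributional derivative of $f$ along $e$.

**Lemma 3.4.** *Let $0<\alpha\le2$. Let $U_1,\dots,U_n$ be open sets with disjoint compact closures in $U$, and let $Z$ be the union of these closures. Let $e_1,\dots,e_n$ be unit vectors.*

*Assume that for all $y\in M^+$ in a neighborhood of $\overline U_i$, the vector of $E^s(y)$ with the same $X^s$-component as $e_i$ lies within $\alpha$ of $e_i$. Then*

$$
\sum_i|\partial_{e_i}f|(U_i)\le C\alpha+C\limsup_{\delta\to0}\frac{\mu(Y^s(\delta)\cap Z)}{\delta},
$$

*where $C$ is independent of $\alpha$, of the sets and of the vectors.*

**Proof.** Put $c=9/(1-\gamma^2)$. For $x\in U_i$ and $w$ in the unit ball of $\mathbb R^{2m}$, set

$$
x'=x+\delta e_i+\alpha\delta w .
$$

Suppose that $x\notin Y^s(c\delta)$ and $x'\notin Y^u(c\alpha\delta)$. Write the two discs as $X^u=g_1(X^s)$ and $X^s=g_2(X^u)$.

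Let $x''$ be the point of the stable disc over $s''=X^s(x+\delta e_i)$. Integrating the hypothesis along the disc gives $|x''-x-\delta e_i|\le\alpha\delta$. Thus $|x''-x'|\le2\alpha\delta$, and $|g_2(g_1(s''))-s''|\le4\alpha\delta$.

By the choice of $c$, the map $g_2\circ g_1$ is defined on the ball of radius $4\alpha\delta/(1-\gamma^2)$ about $s''$. It is a $\gamma^2$-contraction of that ball into itself. Its fixed point gives an intersection of the two discs. By Lemma 2.11, $f(x)=f(x')$ for almost every such $(x,w)$.

Let $dw$ be normalized Lebesgue measure on the unit ball. For small $\delta$ the translates of the $U_i$ are disjoint and lie in $U$. Therefore

$$
\sum_i\int\!\!\int_{U_i}|f(x')-f(x)|\,dx\,dw
\le C\mu\big(Y^s(c\delta)\cap Z\big)+C\mu\big(Y^u(c\alpha\delta)\big).
$$

The last term is at most $C\alpha\delta$ by Lemma 3.2(a).

Let $\varphi_i\in C_c^1(U_i)$ satisfy $|\varphi_i|\le1$. Since $\int w\,dw=0$,

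$$
\frac1\delta\int\!\!\int\varphi_i(x)\big(f(x')-f(x)\big)\,dx\,dw\ \longrightarrow\ -\int f\,\partial_{e_i}\varphi_i\,dx .
$$

Summing over $i$ and taking the supremum over the $\varphi_i$ proves the lemma. ∎

**Completion of the proof of Main Lemma 3.1.** With $\alpha=2$, every unit vector satisfies the hypothesis of Lemma 3.4. Lemma 3.2(a) then shows that $f$ has bounded variation in $U$.

Write $Df=\nu\,|Df|$, where $\nu$ is a Borel field of unit covectors. Define $\zeta$ by $\omega(\zeta,\cdot)=\nu$, and put

$$
J^+=\{x\in U:Q(\zeta(x))\ge0\},\qquad J^-=\{x\in U:Q(\zeta(x))\le0\}.
$$

We prove that $|Df|(J^+)=0$. The same argument with time reversed gives $|Df|(J^-)=0$.

The restriction of the derivative of a function of bounded variation to a $C^1$ hypersurface is normal to that hypersurface [A-F-P(2000), Theorem 3.77]. So on each hypersurface of Lemma 2.9, the vector $\zeta$ is characteristic $|Df|$-almost everywhere, and $Q(\zeta)<0$ there. It follows that

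$$
|Df|(J^+\setminus M^+)=0 .
$$

At a point $x\in J^+\cap M^+$, the covector $\nu(x)$ does not vanish on $E^s(x)$. Otherwise $\zeta(x)$ would belong to the Lagrangian subspace $E^s(x)$, on which $Q$ is negative definite.

Suppose that $|Df|(J^+)>0$. By Lusin's theorem there are $c_0>0$ and a compact set $A\subset J^+\cap M^+$ with $|Df|(A)>0$, such that $\nu|_A$ is continuous and each $x\in A$ has a unit vector $e(x)\in E^s(x)$ with $\nu(x)(e(x))\ge2c_0$.

Fix $0<\alpha\le1$ and take $N$ from Lemma 3.2(b). By the continuity of $E^s$, each $x\in A$ has a neighborhood on which:

- $T^N$ is smooth;
- $e(x)$ satisfies the hypothesis of Lemma 3.4;
- $\nu(y)(e(x))\ge c_0$ for all $y\in A$.

Finitely many of these neighborhoods cover $A$. Let $e_i$ be their vectors. By inner regularity, there are disjoint compact sets $A_i\subset A$, one in each neighborhood, with $\sum_i|Df|(A_i)\ge\frac12|Df|(A)$. Enclose them in open sets $U_i$ with disjoint compact closures inside the respective neighborhoods.

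Lemmas 3.4 and 3.2(b) give

$$
\frac{c_0}{2}\,|Df|(A)\le\sum_i|\partial_{e_i}f|(U_i)\le C\alpha .
$$

The set $A$ and the constants $c_0$ and $C$ do not depend on $\alpha$, so this is impossible for small $\alpha$. Hence $Df=0$ in $U$, and $f$ is almost everywhere constant there. ∎

## §4. Proof of Ergodicity

**Proof of Theorem 2.4.** The Lyapunov exponents were treated in §2. We show that every $f\in\mathcal H$ is constant.

By the Main Lemma, $f$ and $f\circ T$ take constant values $c(B)$ and $c'(B)$ on the lines entering a given ball $B$. Write $B\to B'$ if some nonsingular flight leads from $B$ to $B'$. Such flights form an open set, so

$$
B\to B'\quad\text{implies}\quad c'(B)=c(B'). \tag{4.1}
$$

Since $\Sigma$ is a bijection, every line through the interior of $B$ is an outgoing line of $B$.

Fix $B$. By the proof of Lemma 2.10, there is a line tangent to $B$ that meets the preceding ball $B_-$ and the following ball $B_+$ transversally. Moving it slightly away from $B$ gives $B_-\to B_+$. Moving it slightly into $B$ gives $B_-\to B$ and $B\to B_+$. By (4.1),

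$$
c(B)=c'(B_-)=c(B_+)=c'(B).
$$

Thus $B\to B'$ implies $c(B)=c(B')$.

Suppose that $c$ is not constant. Among pairs of lifted balls with different values, choose a pair $B,B'$ with the smallest gap. No third ball meets the shortest segment between them. Such a ball would be strictly closer to both, and its value would differ from one of theirs. Hence $B\to B'$, a contradiction.

Now let $g$ be bounded with mean zero. By Coudène's theorem, every weak accumulation point of $g\circ T^n$ belongs to $\mathcal H$. It is therefore constant, and so equal to zero. This proves that $T$ is mixing. ∎

**Proof of the Theorem.** After rescaling time and replacing $V$ by $V/(2E)$, the particle has unit mass and unit speed outside the balls. Appendix I shows that each scatterer is admissible, with overhang at most $2E/F$ in the original units. By periodicity, the strict inequalities in the Theorem give (2.3) for some $\tau_0>0$. So Theorem 2.4 applies.

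Every orbit inside a ball leaves it in both time directions (Appendix I), and almost every free orbit enters a ball. Up to a null set, the flow on the whole energy surface is therefore a suspension over $T$, with Liouville measure proportional to $d\mu\,dt$. A suspension over an ergodic map is ergodic. ∎

**Proof of the Corollary.** The difference of the two positions moves on $\mathbb T^d$ as one particle of reduced mass in the potential $V$. The smallest gap is $L_0-2R$, so the hypothesis of the Theorem reads $L_0-2R>4E/F$. ∎

## Appendix I. The Deflection Angle

Let $V$ be a Kubo potential, for a particle of unit mass and energy $1/2$. We show that it is admissible with $\lambda\le1/F$.

Since $-rV'\ge RF$, the potential is strictly decreasing on $(0,R]$ and tends to infinity at zero. Let $V(r_0)=1/2$, and put

$$
\rho(r)=r\sqrt{1-2V(r)},\qquad r\ge r_0.
$$

The function $\rho^2$ has positive derivative on $[r_0,R]$. The radial motion obeys $r^2\dot r^2=\rho^2-b^2$. Thus every orbit in the ball has a single turning point and leaves the ball in finite time.

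Define $g$ by $d\log r=(1-g(\rho))\,d\log\rho$. Then $g=0$ for $\rho>R$, while for $0<\rho\le R$,

$$
g=\frac{\beta}{1+\beta},\qquad \beta=\frac{-rV'(r)}{1-2V(r)} .
$$

The function $\beta$ is decreasing. Hence $g$ decreases from $1$ to $g_0=RF/(1+RF)$.

The classical formula for the deflection, with the substitution $\rho=b/\cos u$, gives

$$
\vartheta(b)=\pi-2\int_b^\infty\frac{b\,(1-g(\rho))\,d\rho}{\rho\sqrt{\rho^2-b^2}}
=2\int_0^{\arccos(b/R)}g\Big(\frac b{\cos u}\Big)\,du .
$$

It follows that

$$
2g_0\arccos\frac bR\le\vartheta\le2\arccos\frac bR,\qquad \vartheta'\le-\frac{2g_0}{h}. \tag{A.1}
$$

The radius $r$ is a smooth function of $\rho^2\in[0,R^2]$. So $1-g(\rho)=\rho^2G(\rho^2)$ with $G$ smooth, and

$$
\vartheta(b)=2\arccos\frac bR-2b\int_0^hG(b^2+t^2)\,dt .
$$

This formula and (A.1) give conditions 1 and 2 of Definition 2.2.

Next, (A.1) gives

$$
\ell_1=\frac2{|\vartheta'|}\le\frac h{g_0},\qquad
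\ell_2=b\tan\frac\vartheta2\le h,\qquad
\kappa_1\ge\frac{2g_0h}{R^2}.
$$

It also gives $\vartheta\ge2g_0h/R$ and $\pi-\vartheta\ge2b/R$. Since $\sin\vartheta\ge\vartheta(\pi-\vartheta)/\pi$, we obtain $\kappa_2\ge4g_0h/(\pi R^2)$. This proves condition 3. Finally,

$$
\ell-h\le h\Big(\frac1{g_0}-1\Big)=\frac h{RF}\le\frac1F .
$$

The other examples of Remark 1.2 are explicit. A hard sphere has $\vartheta=2\arccos(b/R)$ and $\ell_1=\ell_2=h$, so it is admissible with $\lambda=0$. A ball of refractive index $n>1$ has

$$
\vartheta=2\arcsin\frac b{nR}-2\arcsin\frac bR .
$$

Here $\kappa_1,\kappa_2$ are bounded away from zero and $\ell_1,\ell_2$ are bounded, so this scatterer is admissible too. In this case Theorem 2.4 concerns the rays that are not trapped by total internal reflection.

## Appendix II. Estimates for Stable Vectors

We prove Proposition 2.8. For hard scatterers the operators $D_j$ are scalar, and the corresponding linear growth estimates are in [Sim(2009), Appendix II]. Here the $D_j$ are not scalar. The next lemma shows that the resulting error is bounded by the growth of the quadratic forms.

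**Lemma A.2.** *Along every nonsingular orbit,*

$$
|\xi_{j+1}|^2-|\xi_j|^2=\tau_j\,(Q_j^++Q_{j+1}^-)+\epsilon_j,
\qquad |\epsilon_j|\le C\,(Q_{j+1}^+-Q_j^-).
$$

*Consequently, $\sum_{j=i}^{n-1}|\epsilon_j|\le2C\,(Q_n^+-Q_i^-)$.*

**Proof.** Write $\eta=\eta_{j+1}$ and $D_j=\tau_j+A+A'$, where

$$
A=\ell(x_j)-L_j^+,\qquad A'=\ell(x_{j+1})-L_{j+1}.
$$

Both operators are nonnegative and uniformly bounded. By (2.6), the left side of the identity equals $\langle\xi_j^++\xi_{j+1},D_j\eta\rangle$. Hence

$$
\epsilon_j=\langle2\xi_j^++D_j\eta,\ A\eta\rangle+\langle2\xi_{j+1}-D_j\eta,\ A'\eta\rangle .
$$

By condition 3, $\|A\|$ is at most a constant times the least eigenvalue of $K_j$. Therefore

$$
2|\langle\xi_j^+,A\eta\rangle|\le\|A\|\big(|\xi_j|^2+|\eta|^2\big)
\le C\langle K_j\xi_j,\xi_j\rangle+C\langle D_j\eta,\eta\rangle .
$$

Since $\tau_0\le\tau_j\le D_j\le\tau_j+C$, we also have $|\langle D_j\eta,A\eta\rangle|\le C\langle D_j\eta,\eta\rangle$. The terms containing $A'$ are bounded in the same way, with $K_{j+1}$ and $\xi_{j+1}$.

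Now (2.7) gives the bound on $\epsilon_j$. When we sum over $j$, each increment in (2.7) is counted at most twice. ∎

**Vectors that stay in the cone.** Suppose that $Q_j^+\le0$ for all $j\ge0$. Summing Lemma A.2 gives, for $i\le n$,

$$
|\xi_n|^2+\tau_0\sum_{j=i+1}^n|Q_j^-|\le|\xi_i|^2+C|Q_i^-| .
$$

The numbers $|Q_j^-|$ are nonincreasing. Thus

$$
a_n\le Ca_i,\qquad n\,|Q_n^-|\le C\|w\|^2. \tag{A.3}
$$

By (2.7), $\tau_0|\eta_{j+1}|^2\le|Q_j^+|\le|\xi_j|\,|\eta_{j+1}|$. Hence

$$
|\eta_{j+1}|\le|\xi_j|/\tau_0,\qquad |Q_j^+|\le|\xi_j|^2/\tau_0. \tag{A.4}
$$

These bounds give $|\xi_j|+\|w_{j+1}\|\le Ca_j$. In particular, $w$ has bounded forward images.

**Vectors that leave the cone.** Suppose that $Q_i^+>0$ for some $i$, and that the $w_j$ are bounded. Then the $Q_j^\pm$ are bounded, so $\sum|\epsilon_j|<\infty$. But $\tau_j(Q_j^++Q_{j+1}^-)\ge2\tau_0Q_i^+$ for all $j\ge i$. By Lemma A.2, $|\xi_j|\to\infty$, a contradiction. We have proved that

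$$
E^s(x)=\{w:\ Q^+(w_j)\le0\ \text{for all }j\ge0\}. \tag{A.5}
$$

**Dimension and continuity.** Pull the Lagrangian subspace $\{\eta^+=0\}$ at $x_n$ back to $x$. On the resulting subspace, $Q_j^+\le0$ for $j\le n$. A limit of these subspaces is Lagrangian and lies in $E^s(x)$.

On the other hand, $E^s(x)$ meets the $m$-dimensional subspace $\{\eta=0\}$ trivially, because $Q^+$ is positive definite there. So $E^s(x)$ equals that Lagrangian limit.

For each $j$, the inequality in (A.5) is a closed condition over $M^+$. Since the dimension of $E^s$ is constant, this gives continuity.

**The three estimates.** On $M^\varepsilon$ we have $\kappa\le K\le C_\varepsilon$ for some $\kappa=\kappa(\varepsilon)>0$. Let $w\in E^s(x)$ and $x_i\in M^\varepsilon$. Then (2.7) and (A.4) give

$$
|Q_i^-|\ge|Q_i^+|+\kappa|\xi_i|^2\ge(1+\kappa\tau_0)\,|Q_{i+1}^-|,
\qquad a_i^2\le(1+\kappa^{-1})\,|Q_i^-| .
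$$

Each visit to $M^\varepsilon$ thus reduces $|Q^-|$ by a fixed factor. Applying the first bound in (A.3) from the last visit not later than $j$ proves (i), with $\theta_\varepsilon=(1+\kappa\tau_0)^{-1/2}$. The second bound in (A.3) proves (ii).

Finally, if $x\in M^\varepsilon$, then $Q(w)=Q_0^+-\frac12\langle K\xi,\xi\rangle\le-\frac\kappa2|\xi|^2$. By (A.4), $|\eta|\le|\eta_1|+|K\xi|\le C_\varepsilon|\xi|$. This proves (iii). ∎
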